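\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand\bC{\mathbb{C}}
\newcommand\bR{\mathbb{R}}
\newcommand\ii{\mathbf{i}}
\newcommand\e{\varepsilon}
\newcommand\exd{\mathrm{d}}
\newcommand\id{\mathrm{id}}
\newcommand\ad{\mathrm{ad}}
\newcommand\res{\mathrm{res}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\DD{\mathcal{D}}
\newcommand\EE{\mathcal{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\OO{\mathcal{O}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fm{\mathfrak{m}}
\newcommand\ol{\overline}
\newcommand\wt{\widetilde}
\newcommand\tr{\triangleright}

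\title{The Classification of Compact Quantum Homogeneous K\"ahler Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the connected compact quantum homogeneous K\"ahler spaces with factorisable complex structure, making no assumption on the underlying compact quantum group. Up to a change of fibre functor for the isotropy quantum group, each is a product of a flat space, a classical flag manifold, and irreducible quantum flag manifolds with their Heckenberger--Kolb calculi. This is a noncommutative version of the Borel--Matsushima theorem. The proof rests on a braided extension of the Doplicher--Roberts theorem: every finitely generated rigid $C^*$-tensor category with a self-adjoint braiding is the Drinfeld category of a compact Lie group.
\end{abstract}

\maketitle

\section{Introduction}

The search for a differential geometry of quantum groups has been especially successful for one family of examples, the irreducible quantum flag manifolds $\OO_q(G/L)$. Heckenberger and Kolb showed that each of them has a covariant de Rham complex of classical dimension \cite{HK,HKdR}. \'O Buachalla introduced noncommutative K\"ahler structures to describe the metric geometry of these complexes \cite{MMF3}, and Matassa constructed such structures for the whole family \cite{Mat}. Das, \'O Buachalla, and Somberg then collected the properties needed for analysis in the notion of a \emph{compact quantum homogeneous K\"ahler space}, or \emph{CQH-K\"ahler space}, and developed a theory of Dolbeault--Dirac operators at this level of generality \cite{DOS}.

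Their definition allows an arbitrary compact quantum group. It mentions no Lie algebra, no $R$-matrix, and no deformation parameter, and so one would like to know which spaces it describes. Classically the answer is due to Borel and Matsushima \cite{Bor,Mats}: a compact connected homogeneous K\"ahler manifold is the product of a flat torus and a flag manifold.

In this paper we answer the noncommutative question under two standard conditions. The calculus is assumed to be \emph{connected}, meaning that its only closed $0$-forms are the scalars. It is also assumed to be \emph{factorisable} \cite{MMF2}, meaning that the $(a,b)$-forms are the tensor product, in either order, of the $(a,0)$-forms and the $(0,b)$-forms. Both conditions hold for connected complex manifolds and for the Heckenberger--Kolb calculi, and neither can be dropped (Example \ref{eg:hyp}).

\begin{thm}\label{thm:A}
Every connected factorisable CQH-K\"ahler space is a monoidal deformation of a product of
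\begin{enumerate}
\item a compact connected abelian group, with a flat K\"ahler foliation whose leaves are dense,
\item a classical flag manifold, with an invariant K\"ahler metric,
\item finitely many irreducible quantum flag manifolds $\OO_{q_j}(G_j/L_j)$, where $q_j\in\bR_{>0}\setminus\{1\}$, with their Heckenberger--Kolb calculi.
\end{enumerate}
\end{thm}

A monoidal deformation is a change of unitary fibre functor on the representation category of the isotropy quantum group. It preserves all the axioms, so any classification must allow for it. The precise statement is given in Theorems \ref{thm:Hermitian} and \ref{thm:Kahler}. We do not list the fibre functors, nor do we determine the range of $q$ for which the Heckenberger--Kolb metrics are positive definite.

The main difficulty is to produce a Lie algebra from the axioms. We show that the commutation relations between $(1,0)$-forms and $(0,1)$-forms define a braiding $\sigma$ on the representation category of the isotropy quantum group. This braiding is \emph{Hermitian}, which is to say, $\sigma_{Y,Z}^*=\sigma_{Z,Y}$. We then prove the following result, which involves no calculi.

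\begin{thm}\label{thm:B}
Every finitely generated rigid $C^*$-tensor category with simple unit and an Hermitian braiding is unitarily braided equivalent to the Drinfeld category of a compact Lie group.
\end{thm}

For a symmetric braiding this is the theorem of Doplicher and Roberts \cite{DR}, and we reduce to that case by inverting the monodromy of the Knizhnik--Zamolodchikov equations. Once a Lie algebra is available, positivity of the metric forces the calculus to have classical dimension, and this in turn singles out the Hermitian symmetric pairs.

Earlier uniqueness results for calculi start from a given quantum space. Examples are the classification of first-order calculi over $\OO_q(G/L)$ in \cite{HK}, and the non-existence of a covariant K\"ahler structure for the calculus on the full quantum flag manifold of $SU_3$ studied in \cite{COR}. Cocycle deformations of K\"ahler structures are treated in \cite{BG}. Earlier characterisations of Drinfeld--Jimbo quantum groups work over formal power series \cite{Dri}, or prescribe the fusion rules \cite{KW,TW,NY}, or begin with a braiding of diagonal type \cite{Ros,AS}. Theorem \ref{thm:B} may be seen as a non-formal counterpart of Drinfeld's result. See \cite{Pin} for an account of the programme to extend Doplicher--Roberts duality to braided categories.

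Several ingredients are borrowed. Lemma \ref{lem:line} is an instance of the vanishing lemma of Riemann--Hilbert theory \cite{Zhou}, and Boalch used a monodromy map in a related way to compare Hermitian and positive matrices \cite{Boa}. The counting argument of Lemma \ref{lem:rigid} is a special case of one due to Etingof and Penneys \cite{EP}. The Lie algebra of Proposition \ref{prop:Lie} is given by Faulkner's construction \cite{Fau}.

\subsection{Summary of the Paper}

In \S2 we fix notation and describe monoidal deformations.

In \S3 we prove Theorem \ref{thm:B}. This section can be read independently of the others.

In \S4 we construct the Hermitian braiding of a factorisable calculus, and determine its cotangent space.

In \S5 we extend tangent vectors to functionals on the quantum group, and show that they satisfy the Drinfeld--Jimbo relations.

In \S6 we prove the classification, first for Hermitian and then for K\"ahler structures, and discuss examples.

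Two appendices state the results we need on regular singular connections and on quantised enveloping algebras.

\section{Preliminaries on CQH-Hermitian Spaces}

In this section we recall the definitions of \cite{DOS} in the form in which we use them. We employ Sweedler notation, write $Y^\vee$ for the linear dual of $Y$, and take inner products to be linear in the second variable.

\subsection{Quantum Homogeneous Spaces}

Let $\pi:A\to C$ be a surjective Hopf $*$-algebra map between compact quantum group algebras, and put
\[
B:=\{b\in A \mid b_{(1)}\otimes\pi(b_{(2)})=b\otimes 1\},\qquad B^+:=B\cap\ker(\e).
\]
Then $\ker(\pi)=AB^+=B^+A$, and $A$ is flat over $B$. The adjoint action $a\tr b:=a_{(1)}bS(a_{(2)})$ preserves $B$. Denote by $\DD$ the category of finite-dimensional left $C$-comodules. Takeuchi's functor $\Psi(Y):=A\,\square_C\,Y$ is a monoidal equivalence from $\DD$ to the category ${}^A_B\mathrm{mod}_0$ of finitely generated covariant $B$-bimodules satisfying
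\begin{equation}\label{eqn:mod0}
fb=(f_{(-1)}\tr b)f_{(0)}.
\end{equation}
The map $f\mapsto[f]:=(\e\otimes\id)(f)$ identifies $\Psi(Y)/B^+\Psi(Y)$ with $Y$, and $[bf]=[fb]=\e(b)[f]$.

The \emph{matrix} $u$ of a comodule, with respect to a basis $y_i$, is defined by $\Delta_L(y_i)=\sum_j u_{ij}\otimes y_j$. We use inner products for which orthonormal bases have unitary matrices. This makes $\DD$ a rigid $C^*$-tensor category, for which our reference is \cite{NT}.

The dual $A^\vee$ is a $*$-algebra under convolution, with $\phi^*(a)=\ol{\phi(S(a)^*)}$, and it contains $C^\vee$. We write $\Delta(\phi)(a\otimes a'):=\phi(aa')$ and $\ad(\phi)\xi:=\phi_{(1)}\xi S(\phi_{(2)})$. For $Y\in\DD$, the space $Y^\vee$ is a left $C^\vee$-module by $(\phi\xi)(y):=\phi(y_{(-1)})\xi(y_{(0)})$.

A \emph{Yetter--Drinfeld module} is an object $Y\in\DD$ with a left $C$-action satisfying $\Delta_L(h\cdot y)=h_{(1)}y_{(-1)}S(h_{(3)})\otimes h_{(2)}\cdot y_{(0)}$. Such actions correspond to half-braidings
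\[
c_{Z,Y}:Z\otimes Y\to Y\otimes Z,\qquad z\otimes y\mapsto z_{(-1)}\cdot y\otimes z_{(0)},
\]
which are natural and multiplicative in $Z\in\DD$.

\subsection{Hermitian and K\"ahler Structures}

A \emph{CQH-Hermitian space} consists of $B\subseteq A$ as above, a covariant differential $*$-calculus $\Omega^\bullet\in{}^A_B\mathrm{mod}_0$ of total degree $2n$, a covariant complex structure $\Omega^{(\bullet,\bullet)}$, and a coinvariant central real $(1,1)$-form $\kappa$. Multiplication by $\kappa^{n-k}$ is required to be an isomorphism $\Omega^k\to\Omega^{2n-k}$, the associated metric to be positive definite, and the associated integral to be closed. It is a \emph{CQH-K\"ahler space} if $\exd\kappa=0$.

We work mostly with the finite-dimensional bigraded algebra $\Lambda:=\Omega^\bullet/B^+\Omega^\bullet$. It is generated by
\[
V:=\Lambda^1=X\oplus\ol X,\qquad X:=\Lambda^{(1,0)},\qquad \ol X:=\Lambda^{(0,1)},
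\]
and $\ol X=X^*$ is dual to $X$ in $\DD$. Positivity of the metric can be tested on $\Lambda$ \cite[Proposition 4.3]{DOS2}. There it amounts to the \emph{Hodge--Riemann relations}: for every non-zero primitive $\alpha\in\Lambda^{(a,b)}$, with $k=a+b$,
\begin{equation}\label{eqn:HR}
(-1)^{k(k+1)/2}\,\ii^{\,b-a}\,\alpha^*\wedge\alpha\wedge\kappa^{n-k}\in\bR_{>0}\,\kappa^n.
\end{equation}
Together with the Lefschetz decomposition, these imply that the wedge pairing $\Lambda^k\times\Lambda^{2n-k}\to\Lambda^{2n}=\bC\kappa^n$ is perfect.

The map $\eta:B\to V$, given by $\eta(b):=[\exd b]$, is a surjective $C$-comodule map, and
\begin{equation}\label{eqn:eta}
\exd b=b_{(1)}\otimes\eta(b_{(2)}),\qquad \eta(bb')=\eta(b)\e(b')+\e(b)\eta(b').
\end{equation}
We denote its components by $\eta^{(1,0)}$ and $\eta^{(0,1)}$.

\begin{defn}
A CQH-Hermitian space is \emph{connected} if the kernel of $\exd:B\to\Omega^1$ is $\bC1$. It is \emph{factorisable} if, for all $a,b$, the wedge product gives isomorphisms
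\[
\Omega^{(a,0)}\otimes_B\Omega^{(0,b)}\cong\Omega^{(a,b)}\cong\Omega^{(0,b)}\otimes_B\Omega^{(a,0)}.
\]
\end{defn}

\subsection{Monoidal Deformations}\label{subsection:deform}

Let $F$ be a unitary fibre functor on $\DD$. Apply Tannaka--Krein duality to $F$, and to its composite with the restriction functor from $A$-comodules. This gives a surjection $A^F\to C^F$ of compact quantum group algebras, together with unitary monoidal equivalences of comodule categories which commute with restriction, and hence with its adjoint $\Psi$.

These equivalences are implemented by cotensoring with Galois $*$-algebras admitting faithful invariant states \cite{BDV,DV}. Thus they carry comodule $*$-algebras to comodule $*$-algebras, and preserve positive definiteness of invariant Hermitian forms. Transporting $\Omega^\bullet=\Psi(\Lambda)$, together with $\exd$, the bigrading, and $\kappa$, we obtain a CQH-Hermitian space over $A^F$. We call it the \emph{monoidal deformation} along $F$. The construction is reversible, and it preserves connectedness, factorisability, and the K\"ahler condition.

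\section{Hermitian Braidings}\label{section:braid}

In this section $\DD$ is any strict rigid $C^*$-tensor category with simple unit, direct sums, and subobjects. A braiding $\sigma$ on $\DD$ is \emph{Hermitian} if $\sigma_{Y,Z}^*=\sigma_{Z,Y}$, for all $Y,Z$. The adjoint of a braid is then the reversed braid, so that all double braidings and full twists are positive.

\subsection{Drinfeld Categories}

Let $H$ be a compact Lie group with Lie algebra $\fh_\bR$, let $t\in S^2(\fh_\bR)$ be $H$-invariant, and let $\theta\in H$ be central with $\theta^2=1$. The element $\theta$ splits each representation into an even and an odd part, and we denote by $\Sigma_\theta$ the corresponding signed flip. The \emph{Drinfeld category} $\DD(H,t,\theta)$ is the category of finite-dimensional unitary $H$-modules, with associator and braiding
\[
\Phi(t_{12}/\pi\ii,\,t_{23}/\pi\ii),\qquad \Sigma_\theta\circ e^{t}.
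\]
Here $\Phi$ is the Knizhnik--Zamolodchikov (KZ) associator of Appendix \ref{app:KZ}. The following is the precise form of Theorem \ref{thm:B}.

\begin{thm}\label{thm:DR}
If $\DD$ is generated by one object and its dual, and $\sigma$ is an Hermitian braiding, then $(\DD,\sigma)$ is unitarily braided equivalent to some $\DD(H,t,\theta)$.
\end{thm}

\subsection{A Riemann--Hilbert Problem}

Objects $W,Y_1,\dots,Y_m$ define a local system $\LL$ on the space $\mathrm{Conf}_m$ of $m$ distinct labelled points of $\bC$. Its fibre over the real chamber $z_{i_1}<\dots<z_{i_m}$ is the Hilbert space $\Hom(W,Y_{i_1}\otimes\dots\otimes Y_{i_m})$, and an anticlockwise half-turn of two adjacent points acts by $\sigma$. The full twist of any subset of the points is conjugate to a positive operator. The full twist $\Theta$ of all the points is an automorphism of $\LL$.

\begin{lem}\label{lem:line}
Fix distinct real values for all the coordinates but one. The canonical extension $\EE$ to $\mathbb{P}^1$ of the restriction of $\LL$ to the resulting punctured line is trivial.
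\end{lem}

\begin{proof}
The degree of $\EE$ is minus the sum of the traces of its residues. It is both an integer and purely imaginary, and so it is zero. By the Birkhoff--Grothendieck theorem, it suffices to show that a section $f$ vanishing at $\infty$ is zero.

Relabel so that the fixed coordinates are $z_1<\dots<z_{m-1}$, and put $w=z_m$ and $z_0=-\infty$. Parallel transport to the interval $w>z_{m-1}$, inside the upper and the lower half-plane, turns $f$ into holomorphic functions $f_+$ and $f_-$ with values in one Hilbert space. Since the residues are semisimple and imaginary, these functions are bounded, and they are $O(|w|^{-1})$ at infinity.

Transport from this interval to $(z_{k-1},z_k)$ through the upper half-plane is given by $\beta=\id\otimes\sigma_{Y_k\otimes\dots\otimes Y_{m-1},Y_m}$. As $\sigma$ is Hermitian, transport through the lower half-plane is given by $(\beta^*)^{-1}$. So on $(z_{k-1},z_k)$ we have $f=\beta f_+=(\beta^*)^{-1}f_-$. Therefore the function $\langle f_-(\bar w),f_+(w)\rangle$, which is holomorphic on the upper half-plane, has boundary values $\|f(w)\|^2$. By Cauchy's theorem its integral over $\bR$ vanishes, and so $f=0$.
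\end{proof}

\begin{prop}\label{prop:KZ}
For $m=3$ and $m=4$, the local system $\LL$ is the sheaf of solutions of a KZ system.
\end{prop}

\begin{proof}
The space $\mathrm{Conf}_m$ is the product of the affine group and the slice $M=\{z_2=0,\,z_3=1\}$. For $m=3$, let $\ol M=\mathbb{P}^1$. For $m=4$, let $\ol M$ be the blow-up of $\mathbb{P}^1\times\mathbb{P}^1$ at $(0,0)$, $(1,1)$, and $(\infty,\infty)$. The boundary has simple normal crossings, and its components correspond to the subsets $I$ of colliding points, with $2\le|I|<m$. The monodromy around such a component is the full twist of $I$ times a power of $\Theta$, and so it is conjugate to a positive operator. We claim that the canonical extension $\EE$ of $\LL|_M$ is trivial.

For $m=3$ this is Lemma \ref{lem:line}. Let $m=4$, and let $r$ be the rank of $\EE$. By \eqref{eqn:chern}, the classes $c_1(\EE)$ and $\mathrm{ch}_2(\EE)$ are both rational and purely imaginary. Hence they vanish, and Riemann--Roch gives $\chi(\EE)=r$.

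By Lemma \ref{lem:line}, the bundle $\EE$ is trivial on the lines $\{z_1=x\}$, for $x<0$, and the union of these lines is Zariski dense. The canonical bundle has degree $-2$ on them, so Serre duality gives $H^2(\EE)=0$. Thus $\dim H^0(\EE)\geq r$. The bundle is also trivial on the line $\{z_4=2\}$, which meets all the lines above. A section vanishing at one point of this line therefore vanishes everywhere. It follows that $H^0(\EE)\otimes\OO\to\EE$ is generically an isomorphism. Its determinant is a non-zero section of a line bundle with $c_1=0$, and so it has no zeros. This proves the claim.

The logarithmic $1$-forms on $\ol M$ are spanned by the forms $\exd\log(z_i-z_j)$ with $\{i,j\}\neq\{2,3\}$. Hence in a trivialisation the connection is $\exd-\sum P_{ij}\,\exd\log(z_i-z_j)$, with constant $P_{ij}$. The automorphism $\Theta$ extends to $\EE$, so it is constant and commutes with the $P_{ij}$. Define $P_{23}$ by requiring $\sum_{i<j}P_{ij}=\log(\Theta)/2\pi\ii$. The resulting connection on $\mathrm{Conf}_m$ is flat, with sheaf of solutions $\LL$. Finally, up to sign and the addition of $\log(\Theta)/2\pi\ii$, the operators $P_I$ are the residues of $\EE$. So they have imaginary spectrum.
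\end{proof}

\subsection{The Associated Symmetric Category}

Write the polar decomposition of the braiding as
\[
\sigma_{Y,Z}=s_{Y,Z}\circ\exp(t_{Y,Z}).
\]
Then $s$ is unitary and $t$ is self-adjoint. Since $\sigma$ is Hermitian, $s_{Z,Y}s_{Y,Z}=\id$ and $s_{Y,Z}t_{Y,Z}=t_{Z,Y}s_{Y,Z}$. An object $Y$ is \emph{transparent} if $t_{Y,Z}=0$, for all $Z$.

\begin{prop}\label{prop:sym}
There are natural unitaries $a_{Y_1,Y_2,Y_3}$, lying in the linear span of the pure braids, such that $\DD_0:=(\DD,\otimes,a,s)$ is a symmetric $C^*$-tensor category. We have $a=\id$ whenever one of the $Y_i$ is transparent. In terms of the constraints of $\DD_0$, it holds that $t_{Y_1\otimes Y_2,Y_3}=t_{13}+t_{23}$, and the associator of $\DD$ is $\Phi(t_{12}/\pi\ii,t_{23}/\pi\ii)$.
\end{prop}

\begin{proof}
We use the isomorphisms $J_\tau$ and the properties (K1)--(K4) of Appendix \ref{app:KZ}. For $m=3$, put $a:=J_{1(23)}^{-1}J_{(12)3}$. By (K1), this operator depends only on $\LL$, and commutes with all morphisms between such local systems. Hence it is natural in $W$ and in the $Y_i$, and defines an automorphism of $Y_1\otimes Y_2\otimes Y_3$. The pure braids span a $*$-algebra, and $a$ commutes with its commutant, so $a$ lies in this algebra.

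To see that $a$ is unitary, choose any inner product on the space of the KZ system. The operators $P'_{ij}:=-P_{ij}^*$ form another KZ system, and $\Phi(-P^*,-Q^*)=(\Phi(P,Q)^*)^{-1}$. Take adjoints in (K2) and (K3). Since $\sigma$ is Hermitian, we find that the maps $(J_\tau^*)^{-1}$ satisfy (K2) and (K3) for $P'$. So they identify $\LL$ with the solutions of the second system. Computing $a$ from that system gives $a=(a^*)^{-1}$.

Now let $m\in\{3,4\}$. If $\tau'$ comes from $\tau$ by reassociating three blocks, then by (K4) and naturality $J_{\tau'}^{-1}J_\tau$ is the operator $a$ of these blocks, tensored with identities. If $\tau'$ comes from $\tau$ by exchanging two blocks $I$ and $I'$, then two applications of (K2) give $J_\tau e^{2t}J_\tau^{-1}=\exp(2\pi\ii P_{I,I'})$. Both exponents have real spectrum, and so
\begin{equation}\label{eqn:tP}
J_\tau\,t\,J_\tau^{-1}=\pi\ii P_{I,I'},\qquad s=J_{\tau'}^{-1}J_\tau.
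\end{equation}
Thus every edge of the pentagon and of the hexagons has the form $J_{\tau'}^{-1}J_\tau$, and these diagrams commute.

The last sentence of the proposition follows from \eqref{eqn:tP} and (K3). If some $Y_i$ is transparent, then $P_{12}=0$ or $P_{23}=0$, and so $a=\id$. In particular, this gives the unit axioms.
\end{proof}

\begin{lem}\label{lem:rigid}
The category $\DD_0$ is rigid.
\end{lem}

\begin{proof}
Let $Y$ be simple, with dual $\ol Y$ and dimension $d$ in $\DD$, and let $R:\mathbf{1}\to Y\otimes\ol Y$ be an isometry. We work in $\DD_0$ and suppress its associators. The endomorphism $(R^*\otimes\id)(\id\otimes sR)$ of $Y$ is a scalar $\lambda$. If $\lambda\neq0$, then $\ol Y$ is dual to $Y$ in $\DD_0$.

Suppose that $\lambda=0$. For $g\in S_k$, let $R_g$ be obtained from $R^{\otimes k}$ by permuting the copies of $Y$. For $g\neq g'$, the diagram of $R_{g'}^*R_g$ has a loop passing through at least two copies of $R$, and so it has $\lambda$ as a factor. Thus the $R_g$ are orthonormal, and
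\[
k!\le\dim\Hom\big(\mathbf{1},(Y\otimes\ol Y)^{\otimes k}\big)\le d^{2k}.
\]
This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DR}]
By the Doplicher--Roberts theorem \cite{DR,Mug}, the rigid symmetric $C^*$-tensor category $\DD_0$ is unitarily equivalent to the representation category of a compact group $H$, with symmetry $\Sigma_\theta$ for some $\theta$. The generating object is a faithful representation, so $H$ is a Lie group.

The natural family $t$ is a bilinear form on the algebra $\OO(H)$ of representative functions. By Proposition \ref{prop:sym}, it is a derivation at the identity in each variable. Being also symmetric, invariant, and self-adjoint, it lies in $S^2(\fh_\bR)^H$. The same proposition now identifies $\DD$ with $\DD(H,t,\theta)$.
\end{proof}

\section{The Cotangent Space}

Throughout this section and the next, we fix a connected factorisable CQH-Hermitian space. If $n=0$ then $B=\bC$, so we assume that $n\geq1$.

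\subsection{Reduction to Faithful Isotropy}

We begin by discarding the part of the quantum group which acts trivially. Let $u$ be the unitary matrix of an $A$-comodule $U$, and let $p$ be a scalar matrix commuting with $\pi(u)$. The entries of $upu^*$ lie in $B$, and \eqref{eqn:eta} and connectedness give the implication
\begin{equation}\label{eqn:conn}
\eta(upu^*)=0\quad\Longrightarrow\quad up=pu.
\end{equation}

\begin{lem}\label{lem:reduce}
Let $\DD_X\subseteq\DD$ be the full tensor subcategory generated by $X$ and $\ol X$. Let $A_X\subseteq A$ be the Hopf $*$-subalgebra spanned by the coefficients of those $A$-comodules whose restrictions lie in $\DD_X$. Then $B\subseteq A_X$, and the comodule category of $\pi(A_X)$ is $\DD_X$.
\end{lem}

\begin{proof}
Let $U$ be irreducible, and let $p$ project onto its largest $C$-subcomodule lying in $\DD_X$. The matrix $\delta=\eta(upu^*)$ defines a $C$-comodule map $U\to V\otimes U$, by $y_i\mapsto\sum_j\delta_{ij}\otimes y_j$. Tensoring with $V$ preserves $\DD_X$, and by Frobenius reciprocity it preserves the class of objects with no summand in $\DD_X$. Hence $\delta p=p\delta$. Since $upu^*$ is idempotent, we also have $\delta=\delta p+p\delta$. These identities force $\delta=0$, and so $p\in\{0,1\}$ by \eqref{eqn:conn}.

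Every irreducible $C$-comodule occurs in some $U$, and $B$ is spanned by coefficients of those $U$ which contain the trivial one. The lemma follows.
\end{proof}

We replace $A$ by $A_X$. This changes neither $B$ nor $\Omega^\bullet$, and from now on $X$ and $\ol X$ generate $\DD$.

\subsection{The Braiding of a Factorisable Calculus}

\begin{prop}\label{prop:YD}
The formula $\pi(a)\cdot\eta(b)=\eta(a\tr b)$ makes $X$ and $\ol X$ into Yetter--Drinfeld modules. The wedge product vanishes on the image of $\id+c_{V,V}$, and $c_{\ol X,X}$ is inverse to $c_{X,\ol X}$.
\end{prop}

\begin{proof}
For $b,b'\in B^+$, the identity $b'b=(b'_{(1)}\tr b)b'_{(2)}$ shows that $b'\tr b\in(B^+)^2$. So the adjoint action makes $W:=B^+/(B^+)^2$ into a $C$-module. Apply $\exd$ to \eqref{eqn:mod0}, for a $1$-form $\omega$, and use \eqref{eqn:mod0} again for $\exd\omega$. This gives $\omega\wedge\exd b=-\exd(\omega_{(-1)}\tr b)\wedge\omega_{(0)}$, and hence
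\begin{equation}\label{eqn:cross}
v\wedge\eta(b)=-\eta(v_{(-1)}\tr b)\wedge v_{(0)},\qquad\text{for }v\in V,\ b\in W.
\end{equation}

Take $v\in X$, and consider the component of bidegree $(1,1)$. As $\wedge$ is injective on $\ol X\otimes X$, we see that the subspace $\ker(\eta^{(0,1)})\subseteq W$ is stable under the entries of the matrix $u$ of $X$. This matrix acts invertibly on $W^{\dim X}$, with inverse $S(u)$. If an invertible operator preserves a subspace of finite codimension, then so does its inverse. The entries of $u$ and $S(u)$ generate $C$, and so $\ker(\eta^{(0,1)})$ is a $C$-submodule. The same argument applies to $\ker(\eta^{(1,0)})$.

Thus the action is well-defined. The Yetter--Drinfeld condition follows from the identity $\Delta(a\tr b)=a_{(1)}b_{(1)}S(a_{(3)})\otimes a_{(2)}\tr b_{(2)}$. The remaining claims follow from \eqref{eqn:cross} and factorisability.
\end{proof}

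\begin{prop}\label{prop:herm}
There is an Hermitian braiding $\sigma$ on $\DD$ such that $c_{Z,X}=\sigma_{Z,X}$ and $c_{Z,\ol X}=\sigma_{\ol X,Z}^{-1}$, for all $Z\in\DD$.
\end{prop}

\begin{proof}
Let $x_i$ be an orthonormal basis of $X$, with matrix $u$, and write $h\cdot x_k=\sum_l\rho_{lk}(h)x_l$. Since $(a\tr b)^*=S(a)^*\tr b^*$, we have $h\cdot v^*=(S(h)^*\cdot v)^*$. Therefore
\[
c(x_i^*\otimes x_k)=\sum_{j,l}\rho_{lk}(Su_{ji})\,x_l\otimes x_j^*,\qquad
c(x_l\otimes x_j^*)=\sum_{m,p}\ol{\rho_{pj}(u_{ml})}\,x_p^*\otimes x_m.
\]
These two matrices are mutually inverse. By the antipode axiom, the inverse of the first also has entries $\rho_{ml}(u_{pj})$. Hence $\rho_{ml}(u_{pj})=\ol{\rho_{pj}(u_{ml})}$, which says that $c_{X,X}$ is self-adjoint.

For a Yetter--Drinfeld module $Y$, let $Y^\dagger$ be the same comodule with the half-braiding $(c_{Z,Y}^*)^{-1}$. This operation preserves tensor products and takes duals to duals. Self-adjointness of $c_{X,X}$ means that $X$ and $X^\dagger$ have trivial double braiding, and this property passes to tensor products and duals. So if $Y$ and $Z$ are tensor words in $X$ and its Yetter--Drinfeld dual, then $Y$ and $Z^\dagger$ have trivial double braiding. In other words, $c_{Z,Y}=c_{Y,Z}^*$.

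It follows that on such words $c$ is natural for all comodule maps, in both variables. It therefore extends to an Hermitian braiding of $\DD$. The formula for $c_{Z,\ol X}$ holds for the generator $Z=X$, and hence for all $Z$.
\end{proof}

The braiding is determined by the multiplication of $\Lambda$, so it is transported by monoidal deformations. Its transpose is an Hermitian braiding on the category of modules $Y^\vee$. We apply Theorem \ref{thm:DR} to this category, obtaining a triple $(H,t,\theta)$, and we \emph{replace our space by its monoidal deformation along the standard fibre functor} of Appendix \ref{app:DJ}.

In the notation of that appendix, each $Y^\vee$ is now both an $H$-module and a $U_t(\fh)$-module. We have a $*$-algebra map $U_t(\fh)\to C^\vee$ preserving coproducts, and the transpose of $\sigma$ is $\Sigma_\theta\circ\mathcal{R}$. We put
\[
T:=X^\vee,\qquad N:=\dim(T),
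\]
and note that $T$ is a faithful $H$-module.

\subsection{Classical Dimension}

In this subsection we use the Hodge--Riemann relations to find all the relations of $\Lambda$. Denote by $\wt\Lambda$ the quotient of the tensor algebra of $V$ by the ideal generated by the image of $\id+c_{V,V}$. It surjects onto $\Lambda$.

\begin{lem}\label{lem:PBW}
It holds that $\theta=1$, and that $\dim\wt\Lambda^{(a,b)}\le\binom Na\binom Nb$.
\end{lem}

\begin{proof}
Suppose that $X$ has an odd summand. By the triangular form of $\mathcal{R}$, this summand contains an extremal weight vector $x$ for which $\sigma(x^*\otimes x)$ is a negative multiple of $x\otimes x^*$. Then $x^*\wedge x$ is a positive multiple of $x\wedge x^*$. This contradicts \eqref{eqn:HR}, applied to $x$ and to $x^*$. So $\theta=1$.

Order a weight basis $x_i$ of $X$ by height. Then $\sigma(x_i\otimes x_j)$ is a positive multiple of $x_j\otimes x_i$, plus terms $x_k\otimes x_l$ with $k>j$. Hence in $\wt\Lambda$ a product $x_ix_j$, with $i\le j$, is a combination of lexicographically larger words. It follows that strictly decreasing monomials span $\wt\Lambda^{(\bullet,0)}$. The same argument applies to $\wt\Lambda^{(0,\bullet)}$, and the mixed relations move $X$ to the left of $\ol X$.
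\end{proof}

\begin{prop}\label{prop:dim}
We have $N=n$ and $\Lambda=\wt\Lambda$, with $\dim\Lambda^{(a,b)}=\binom na\binom nb$. Moreover, $t$ vanishes on the antisymmetric tensors in $T\otimes T$.
\end{prop}

\begin{proof}
Put $h_p:=\dim\Lambda^{(p,0)}$ and $h(x):=\sum_ph_px^p$. By factorisability, $\Lambda^{(n,0)}$ is spanned by one element $\omega$, we have $h_p=0$ for $p>n$, and the pairing $\Lambda^{(p,0)}\times\Lambda^{(n-p,0)}\to\bC\omega$ is perfect. Define an Hermitian form $Q_p$ on $\Lambda^{(n-p,p)}$ by
\[
Q_p(\alpha,\beta)\,\kappa^n=(-1)^{n(n+1)/2}\,\ii^{-n}\,\alpha^*\wedge\beta.
\]
We compute its signature in two ways.

The Lefschetz decomposition is orthogonal for $Q_p$. By \eqref{eqn:HR}, the form has sign $(-1)^{p+j}$ on $\kappa^j$ times the primitive forms. This summand has dimension $h_{p+j}h_{p-j}-h_{p+j+1}h_{p-j-1}$. So the signature is $\sum_{j\in\mathbb{Z}}(-1)^{p+j}h_{p+j}h_{p-j}$, which is the coefficient of $x^{2p}$ in $h(x)h(-x)$.

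For the second computation, let $Y:=\Lambda^{(n-p,0)}$, and let $\rho$ be the action of $C$ on $Y$ given by the half-braiding $\sigma_{Z,Y}$. Choose an orthonormal basis $y_i$ whose matrix satisfies $S^2(u_{ij})=r_ir_j^{-1}u_{ij}$, where $r$ is the positive diagonal matrix given by the Woronowicz character. Let $y^a\in\Lambda^{(p,0)}$ satisfy $y^a\wedge y_i=\delta_{ai}\omega$. By Proposition \ref{prop:YD} and the hexagon identities, $y_i^*\wedge y_k=(-1)^{n-p}\sum_{j,l}\rho_{lk}(Su_{ji})\,y_l\wedge y_j^*$. Hence
\[
\big(y_i\wedge(y^a)^*\big)^*\wedge\big(y_k\wedge(y^b)^*\big)=(-1)^{n-p}\,\rho_{ak}(Su_{bi})\,\omega\wedge\omega^*.
\]
On the other hand, $\sigma^{-1}(y_k\otimes y_b)=\sum_{i,a}\rho_{ak}(S^{-1}u_{bi})\,y_i\otimes y_a$. So, up to a constant independent of $p$, the Gram matrix of $(-1)^pQ_p$ is
\[
(r^{-1}\otimes1)\,\sigma_{Y,Y}^{-1}\,(1\otimes r)=(r^{-1/2}\otimes r^{1/2})\,\sigma_{Y,Y}^{-1}\,(r^{-1/2}\otimes r^{1/2}),
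\]
where we have used that $\sigma$ commutes with $r\otimes r$. The case $p=0$ shows that the constant is positive. The positive and negative spectral subspaces of $\sigma_{Y,Y}$ correspond, in the Drinfeld category, to the symmetric and the antisymmetric tensors. Thus $\sigma_{Y,Y}$ has signature $\dim(Y)=h_p$, and $Q_p$ has signature $(-1)^ph_p$.

Comparing the two answers gives
\[
h(x)h(-x)=h(-x^2).
\]
Write $h(x)=\prod_{i=1}^n(1+\lambda_ix)$. Squaring permutes the non-zero numbers $\lambda_i$, so they have modulus one, and $N=\sum_i\lambda_i\le n$. Since $h_n\neq0$, Lemma \ref{lem:PBW} gives $n\le N$. Hence every $\lambda_i$ equals $1$, and the first assertion follows.

In particular, the $(-1)$-eigenspace of $\sigma_{X,X}$ has dimension $\binom N2$, and so it is the whole negative spectral subspace. This says that $e^t=\id$ on the antisymmetric tensors.
\end{proof}

\subsection{Hermitian Symmetric Pairs}

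Let $\fl\subseteq\fh$ be the smallest subspace with $t\in\fl\otimes\fl$. It is an $H$-stable and $*$-stable ideal, and $t$ is the inverse of a non-degenerate invariant form on $\fl$. Decompose
\[
T=T_0\oplus T_+,\qquad T_+=T_1\oplus\dots\oplus T_\ell,
\]
where $\fl$ acts trivially on $T_0$, and $T_1,\dots,T_\ell$ are non-trivial simple $\fl$-modules.

\begin{prop}\label{prop:Lie}
We have $\fl=\fl_1\oplus\dots\oplus\fl_\ell$, where $\fl_j$ acts faithfully on $T_j$ and trivially on the other summands. Each $\fg_j:=T_j^\vee\oplus\fl_j\oplus T_j$ is a simple Lie algebra, graded in degrees $-1,0,1$. The form on $\fl$ extends to a non-degenerate invariant form on $\fg:=\bigoplus_j\fg_j$.
\end{prop}

\begin{proof}
For $x\in T_j$ and $\phi\in T_j^\vee$, let $[x,\phi]\in\fl$ be the contraction of $t$ with the functional $y\mapsto\phi(yx)$. These elements span an ideal $\fl_j$, and $\fl=\sum_j\fl_j$ because $T$ is faithful. For $j\neq k$, Proposition \ref{prop:dim} shows that $t$ vanishes on $T_j\otimes T_k$, so $\fl_j$ acts trivially on $T_k$. Thus $\fl_j$ acts faithfully on $T_j$, and the sum is direct and orthogonal.

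Declare $T_j$ and $T_j^\vee$ to be abelian. The Jacobi identities involving an element of $\fl_j$ hold by invariance of $t$. Since $[[x,\phi],x']=(\phi\otimes\id)t(x\otimes x')$, the others say that $t$ kills antisymmetric tensors and has symmetric image. So $\fg_j$ is a Lie algebra. The form on $\fl_j$, together with the pairing of $T_j$ and $T_j^\vee$, is invariant.

A non-zero graded ideal meets $T_j$ or $T_j^\vee$, by faithfulness, and so it is the whole of $\fg_j$. The radical is graded and $\fg_j$ is perfect, so $\fg_j$ is semisimple. The grading is then inner, all ideals are graded, and $\fg_j$ is simple.
\end{proof}

Gradings of this kind are exactly those which define the irreducible flag manifolds $G_j/L_j$. The simple roots of $\fg_j$ are those of $\fl_j$ together with the lowest weight $\alpha_j$ of $T_j$. On the weights of $\fg_j$, the form $(-,-)$ defined by $t$ is $\log(q_j)$ times the standard one, for some positive $q_j\neq1$. We write
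\[
U_q(\fg):=\bigotimes_jU_{q_j}(\fg_j),\qquad \OO_q(G/L):=\bigotimes_j\OO_{q_j}(G_j/L_j),
\]
and define $\OO_q(G)$ likewise. The Levi subalgebra $U_q(\fl)$ is a Hopf subalgebra of $U_t(\fh)$.

Let $\zeta_j\in\fl_j$ be the grading element, and put $\zeta:=\sum_j\zeta_j$. It acts on $T$ as the projection onto $T_+$, so it is $H$-invariant. Thus $\zeta$ is a central primitive element of $C^\vee$.

Finally, let $X=X_0\oplus X_+$ be the dual decomposition, and put $V_0:=X_0\oplus\ol{X}_0$. The braiding of $V_0$ with any object is the flip. Hence $C$ acts trivially on $V_0$, and the coefficients of $V_0$ act trivially on $V$.

\section{Recovering the Quantum Group}

So far we have identified only the isotropy quantum group and its action on the tangent space. In this section we construct an action of all of $U_q(\fg)$.

\subsection{Extending Tangent Vectors}

\begin{prop}\label{prop:extend}
The map $\eta^{(1,0)}$ extends to a linear map $\wt\eta:A\to X$ satisfying
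\[
\wt\eta(aa')=\wt\eta(a)\e(a')+\pi(a)\cdot\wt\eta(a'),\qquad
\Delta_L(\wt\eta(a))=\pi\big(a_{(1)}S(a_{(3)})\big)\otimes\wt\eta(a_{(2)}).
\]
\end{prop}

\begin{proof}
We treat the components in $X_+$ and in $X_0$ separately.

\emph{The component in $X_+$.} By flatness, $I:=\ker(\pi)$ is isomorphic to $A\otimes_BB^+$. So a map $\iota:I\to V$ is well-defined by $\iota(ab):=\pi(a)\cdot\eta(b)$. It is colinear for the adjoint coaction, by the Yetter--Drinfeld condition. Since $ba=a_{(2)}(S^{-1}(a_{(1)})\tr b)$, we have
\[
\iota(aya')=\pi(a)\cdot\iota(y)\,\e(a'),\qquad\text{for }y\in I.
\]
In particular, $\iota(I^2)=0$. The eigenspaces $A_d$ of the derivation $a\mapsto\zeta(a_{(1)})a_{(2)}-a_{(1)}\zeta(a_{(2)})$ grade $A$. As $\zeta$ is central in $C^\vee$, we have $A_d\subseteq I$ for $d\neq0$. The map which equals $\iota$ on $A_1$, and zero on the other $A_d$, takes values in $X_+$ and has the required properties.

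\emph{The component in $X_0$.} Let $\eta_0$ be the $X_0$-component of $\eta$. By a \emph{connection} on $Y\in\DD$ we mean a $C$-colinear map $\nabla:\Psi(Y)\to X_0\otimes Y$ satisfying
\[
\nabla(bf)=\eta_0(b)\otimes[f]+\e(b)\nabla f.
\]
Connections exist, since $Y$ is a summand of an $A$-comodule. By \eqref{eqn:mod0}, and triviality of the action on $X_0$, we have $\nabla(fb)=\nabla(bf)$. So the Leibniz rule defines a tensor product of connections. For a morphism $\phi:Y\to Z$ of objects with connection, the difference $\nabla\Psi(\phi)-(\id\otimes\phi)\nabla$ factors through a morphism $\delta(\phi):Y\to X_0\otimes Z$. The operation $\delta$ is a derivation for composition and for tensor products. We seek connections on all objects, compatible with tensor products, for which $\delta=0$.

For a Yetter--Drinfeld module $Y$, let $A$ act on $\Psi(Y)$ by
\[
a\tr(x\otimes y):=a_{(1)}xS(a_{(3)})\otimes\pi(a_{(2)})\cdot y.
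\]
Then $\Psi(c)(f\otimes g)=(f_{(-1)}\tr g)\otimes f_{(0)}$. As $\Lambda=\wt\Lambda$ is a Yetter--Drinfeld algebra, $\Omega^\bullet$ is an $A$-module algebra. The map $\exd$ is $A$-linear on $B$ by Proposition \ref{prop:YD}, and hence on all of $\Omega^\bullet$.

For $f\in\Omega^{(0,1)}$, let $\nabla f$ be the component of $[\exd f]$ in $X_0\wedge\ol X\cong X_0\otimes\ol X$. This is a connection on $\ol X$, and $\nabla(a\tr f)=\pi(a)\cdot\nabla f$. Since $X_0$ braids with every object by the flip, it follows that
\[
\nabla\big((f_{(-1)}\tr g)\otimes f_{(0)}\big)=(\id\otimes c)\nabla(f\otimes g).
\]
Thus $\delta$ kills the braiding of $\ol X$ with itself. Give the dual of $\ol X$ the unique connection for which $\delta$ kills the evaluation. Then $\delta$ also kills the coevaluation, and so it kills all braidings between tensor words in $\ol X$ and its dual.

The constraints $a$ and $s$ of Proposition \ref{prop:sym} are linear combinations of braids, so $\delta$ kills them too. They agree with the constraints of $\DD$ when one argument is the transparent object $X_0$. We may therefore regard $\delta$, after transposing, as a derivation on tensor words in the symmetric category of $H$-modules.

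Each component $\delta_\xi$, for $\xi\in X_0^\vee$, now gives a deformation $\phi\mapsto\phi+\epsilon\,\delta_\xi(\phi)$ of the forgetful functor. This extends from words to a symmetric fibre functor over $\bC[\epsilon]/(\epsilon^2)$. Such functors correspond to torsors under the complexification of $H$ \cite[Theorem 3.2]{DM}. This group is smooth, and so the deformation is trivial. Hence there are maps $\gamma_Y:Y\to X_0\otimes Y$, obeying the Leibniz rule for tensor products, such that
\[
\delta(\phi)=\gamma_Z\phi-(\id\otimes\phi)\gamma_Y.
\]
Averaging over $H$, we can take the $\gamma_Y$ to be morphisms. The connections $f\mapsto\nabla f-\gamma[f]$ are then natural and compatible with tensor products. They extend from words to all $C$-comodules.

Apply this to the comodule algebra $C$, for which $\Psi(C)=A$. The map $\wt\eta_0:=(\id\otimes\e)\nabla$ is a derivation at $\e$, and it extends $\eta_0$. Naturality gives $\nabla a=\wt\eta_0(a_{(1)})\otimes\pi(a_{(2)})$. Colinearity of $\nabla$ is now the second identity of the proposition.
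\end{proof}

For $e\in T$, put $\wt e:=e\circ\wt\eta\in A^\vee$, and denote the space of these functionals by $\wt T$. The second identity of the proposition implies that
\begin{equation}\label{eqn:ad}
\ad(\phi)\wt e=\wt{\phi e}\quad\text{for }\phi\in C^\vee,\qquad\qquad C^\vee\,\wt T=\wt T\,C^\vee.
\end{equation}

\subsection{The Drinfeld--Jimbo Relations}

We say that $E\in A^\vee$ is \emph{$\mu$-primitive} if $\Delta(E)=E\otimes1+K_\mu\otimes E$. We say that it is \emph{tangent} if $E|_B=e\circ\eta$, for some $e\in V^\vee$. The following properties of a $\mu$-primitive element follow directly from its coproduct.
\begin{enumerate}
\item[(P1)] We have $E(a\tr b)=K_\mu(a)E(b)$. So if $E$ is tangent, then $e(h\cdot v)=K_\mu(h)e(v)$.
\item[(P2)] If $E|_B=0$, then $E$ vanishes on $AB^+$, which is to say, $E\in C^\vee$.
\item[(P3)] The element $E^*$ is $\mu$-primitive, and $E^*(b)=-\ol{E(b^*)}$ for $b\in B$. So if $E$ is tangent, then $E^*$ is tangent.
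\end{enumerate}

\begin{lem}\label{lem:comm}
Let $E$ and $E'$ be tangent, and respectively $\mu$-primitive and $\nu$-primitive. Suppose that $K_\mu E'=\lambda E'K_\mu$ and $EK_\nu=\lambda K_\nu E$, for some $\lambda\neq0$. Then $D:=EE'-\lambda E'E$ is $(\mu+\nu)$-primitive and tangent.
\end{lem}

\begin{proof}
The mixed terms in $\Delta(D)$ cancel, which gives the first claim. By (P1) and the commutation relations, $(e\otimes e')\circ c=\lambda\,e'\otimes e$ and $(e'\otimes e)\circ c=\lambda^{-1}e\otimes e'$. So $e\otimes e'-\lambda\,e'\otimes e$ kills the image of $\id+c$. By Proposition \ref{prop:dim}, it defines a functional $\phi$ on $\Lambda^2$.

On $\Omega^1\subseteq A\otimes V$, consider the two functionals $\omega\mapsto\phi[\exd\omega]$ and $E\otimes e'-\lambda E'\otimes e$. Each of them satisfies
\[
\psi(b\omega)=\phi\big(\eta(b)\wedge[\omega]\big)+\e(b)\psi(\omega).
\]
Their difference therefore depends only on $[\omega]$. Taking $\omega=\exd b$ shows that $D(b)$ depends only on $\eta(b)$.
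\end{proof}

\begin{prop}\label{prop:DJ}
The map $U_q(\fl)\to C^\vee$ extends to a $*$-algebra map $U_q(\fg)\to A^\vee$, which preserves coproducts and whose image contains $\wt T_+$.
\end{prop}

\begin{proof}
Let $e_j$ be a lowest weight vector of the $U_q(\fl)$-module $T_j$, and put
\[
E_j:=\wt e_j,\qquad K_j:=K_{\alpha_j},\qquad F_j:=E_j^*K_j^{-1}.
\]
Since $\mathcal{R}(e_j\otimes y)=e_j\otimes K_jy$, we have $e_j(h\cdot x)=K_j(h)e_j(x)$. So $E_j$ is $\alpha_j$-primitive. By \eqref{eqn:ad}, it has weight $\alpha_j$, it commutes with the generators $F_\alpha$ of $U_q(\fl)$, and it generates $\wt T_j$ under the adjoint action. Taking adjoints shows that $F_j$ commutes with the generators $E_\alpha$ of $U_q(\fl)$.

Put $\mu=\alpha_j+\alpha_k$. Lemma \ref{lem:comm}, applied to $E_j$ and $E_k^*$, shows that $D:=[E_j,F_k]K_k$ is $\mu$-primitive and tangent. As $D$ commutes with $\zeta$, the corresponding functional on $V$ is supported on $V_0$. But $C$ acts trivially on $V_0$, and $K_\mu\neq\e$. So this functional vanishes by (P1), and $D\in C^\vee$ by (P2).

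The $H$-submodule generated by $T_j$ is a sum of some of the $T_i$. Its determinant is a one-dimensional $H$-module, and so it corresponds to a grouplike element $g\in C$. The unitary part of the braiding with a one-dimensional module is the flip. Hence this flip is a comodule map, which means that $g$ is central. Moreover $K_\mu(g)\neq1$, since $\alpha_i$ has positive standard pairing with the sum of the weights of $T_i$, and $q_i$ is constant on $H$-orbits. Expanding $D(gh)=D(hg)$ now gives
\[
(K_\mu(g)-1)\,D=D(g)\,(K_\mu-\e).
\]
Comparing weights, we see that $[E_j,F_k]=0$ for $j\neq k$, and that $[E_j,F_j]=c_j(K_j-K_j^{-1})$ for some scalar $c_j$.

To find the sign of $c_j$, take a finite-dimensional unitary module on which $F_j\neq0$. Among the weight vectors $v$ with $F_jv\neq0$, choose one of maximal $\zeta$-weight. Then $F_jE_jv=0$, and so $E_jv=0$. The commutator $[E_j,F_j]$ is positive on $v$, and it is non-positive on the last non-zero vector $F_j^iv$. Hence $c_j$ is real and non-zero, with the sign of $(\alpha_j,\alpha_j)$. After rescaling $e_j$, we obtain the standard commutation relation.

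The quantum Serre relations now hold on every finite-dimensional module, by the usual argument. For distinct simple roots $\alpha,\beta$, the operator $\ad(E_\alpha)^{1-a_{\alpha\beta}}E_\beta$ is a lowest weight vector of positive weight in a finite-dimensional $U_{q_\alpha}(\mathfrak{sl}_2)$-module, and so it is zero. The relations for the $F_\alpha$ follow by taking adjoints.
\end{proof}

\subsection{The Classical Directions}

The $*$-characters of $A$ form a compact group, whose Lie algebra consists of the skew-adjoint primitive elements of $A^\vee$. Let $G_0$ be the identity component of the closed subgroup commuting with $U_q(\fg)$, and let $\fg_0$ be its real Lie algebra. Denote by $\mathcal{U}\subseteq A^\vee$ the algebra generated by $\fg_0$ and $U_q(\fg)$.

\begin{lem}\label{lem:dense}
For each $\xi\in\wt T_0$, there are scalars $\lambda_j$ such that $\xi-\sum_j\lambda_j\zeta_j\in\fg_0\otimes_\bR\bC$. Moreover, the space $\mathcal{U}\,C^\vee$ separates the points of $A$.
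\end{lem}

\begin{proof}
The element $\xi$ is primitive, and it commutes with $U_q(\fl)$ by \eqref{eqn:ad}. By Lemma \ref{lem:comm}, the commutator $[\xi,E_j]$ is tangent. It has weight $\alpha_j$, and this weight occurs once in $V^\vee$. So $[\xi,E_j]-\lambda_jE_j$ vanishes on $B$, for some $\lambda_j$. By (P2) this difference lies in $C^\vee$. Having non-zero $\zeta$-weight, it is zero.

In the same way $[\xi,F_j]$ is a multiple of $F_j$. The multiple is $-\lambda_j$, because $\xi$ commutes with the non-zero element $[E_j,F_j]$. Thus $\xi-\sum_j\lambda_j\zeta_j$ commutes with $U_q(\fg)$, and so does its adjoint. This proves the first claim.

Consequently $\mathcal{U}$ contains $\wt T$ and $\wt T^*$. By \eqref{eqn:ad}, the space $\mathcal{U}\,C^\vee$ contains the $*$-algebra generated by $\wt T$ and $C^\vee$. Let $u$ be the unitary matrix of any finite-dimensional $A$-comodule, and let $p$ commute with the image of this $*$-algebra. Proposition \ref{prop:extend} gives
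\[
\eta^{(1,0)}(upu^*)=p\,\wt\eta(uu^*)=0.
\]
The same holds for $p^*$, so $\eta(upu^*)=0$. By \eqref{eqn:conn}, the matrix $p$ commutes with $u$. The second claim now follows from the double commutant theorem.
\end{proof}

\section{The Classification}

In this section we assemble the results above, and then look at some consequences and examples.

\subsection{CQH-Hermitian Spaces}

We first describe the commutative factor. Let $G_0$ be a compact connected group, and let $H_0$ be a closed Lie subgroup, with Lie algebra $\fh_0$. Let $\fm\supseteq\fh_0$ be a finite-dimensional $H_0$-stable subalgebra of the Lie algebra of $G_0$. It defines an invariant foliation of $G_0/H_0$. The representative leafwise forms, which is to say those induced from the exterior algebra of $(\fm/\fh_0)^\vee$, make up a covariant calculus over $\OO(G_0/H_0)$. We call such a calculus \emph{classical}. When there is a single leaf, it is the usual de Rham complex of representative forms.

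\begin{thm}\label{thm:Hermitian}
Let $(B\subseteq A,\Omega^\bullet,\Omega^{(\bullet,\bullet)},\kappa)$ be a connected factorisable CQH-Hermitian space. After replacing $A$ by $A_X$ and applying a monoidal deformation, there is an isomorphism of bigraded differential $*$-calculi
\[
\Omega^\bullet\cong\Omega_0^\bullet\otimes\Omega^\bullet_{q_1}(G_1/L_1)\otimes\dots\otimes\Omega^\bullet_{q_\ell}(G_\ell/L_\ell).
\]
Here $\Omega_0^\bullet$ is a connected classical calculus, and the other factors are Heckenberger--Kolb calculi, with $q_j\in\bR_{>0}\setminus\{1\}$. The isomorphism is equivariant along a Hopf $*$-algebra map $A\to\OO(G_0)\otimes\OO_q(G)$. It takes $\kappa$ to a sum $\kappa_0+\dots+\kappa_\ell$ of coinvariant $(1,1)$-forms on the factors.
\end{thm}

\begin{proof}
The commuting actions of $G_0$ and $U_q(\fg)$ define a Hopf $*$-algebra map
\[
\res:A\to\OO(G_0)\otimes\OO_q(G).
\]
Let $b\in B$ satisfy $\res(b)=0$. Then $b$ is killed by $\mathcal{U}$, and so by $\mathcal{U}\,C^\vee$, since it is coinvariant. Thus $\res$ is injective on $B$, by Lemma \ref{lem:dense}. Moreover, $\res(B)\subseteq\OO(G_0)\otimes\OO_q(G/L)$.

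We claim that $\res(B)$ contains $1\otimes\OO_q(G/L)$. Let $\varpi$ be the sum of the fundamental weights dual to the roots $\alpha_j$, and let $k\varpi$ be a positive multiple lying in the root lattice. Every simple factor of $U_q(\fg)$ acts non-trivially. Hence every irreducible representation of the adjoint group occurs in some $A$-comodule, and in particular $V_{k\varpi}$ does.

Let $u$ be the matrix of such a comodule, and let $p$ be the spectral projection of $\zeta(u)$ for the eigenvalue $k\varpi(\zeta)$. Then $p$ commutes with $\pi(u)$ and with $G_0$. On $V_{k\varpi}$ it is the projection onto the line of a highest weight vector $v$. Restricting $upu^*$, we see that $\res(B)$ contains the products $1\otimes c_{f,v}c_{f',v}^*$ of matrix coefficients of $V_{k\varpi}$. As $k$ varies, these products span $\OO_q(G/L)$ \cite{Sto,HK}. This proves the claim.

It follows that $\res(B)$ is a covariant $\OO_q(G/L)$-submodule of $\OO(G_0)\otimes\OO_q(G/L)$. By Takeuchi's equivalence, it has the form $B_0\otimes\OO_q(G/L)$. The space $B_0$ is a translation invariant unital $*$-subalgebra of $\OO(G_0)$. Hence $B_0=\OO(G_0/H_0)$, where $H_0$ consists of the characters in $G_0$ which agree with $\e$ on $B$. These characters factor through $C$, so they act faithfully on $T$, and $H_0$ is a Lie group.

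The calculus is covariant for $\OO(G_0)\otimes\OO_q(G)$, and its first-order part is determined by the tangent space $V^\vee\circ\eta$. The summands $T_j$, and their conjugates, are the restrictions to $B$ of $U_q(\fl)E_j$ and $U_q(\fl)F_j$. These are the tangent spaces of the two irreducible calculi of \cite{HK}.

Let $\fm$ consist of those elements of $\fg_0$ whose restrictions to $B$ lie in $V_0^\vee\circ\eta$. By Lemma \ref{lem:dense}, the complexification of $\fm/\fh_0$ is $V_0^\vee$. By Lemma \ref{lem:comm}, the bracket of two elements of $\fm$ is tangent. It has $\zeta$-weight zero, and so it lies in $\fm$. Thus $\fm$ defines a classical calculus $\Omega_0^\bullet$, and the two sides of the claimed isomorphism have the same first-order part.

Both sides are therefore quotients of the maximal prolongation of this first-order calculus. The derivation of \eqref{eqn:cross} is valid in the maximal prolongation, so its fibre is a quotient of $\wt\Lambda$, which has dimension $4^n$. The fibre of $\Omega^\bullet$ has dimension $4^n$ by Proposition \ref{prop:dim}. So does the fibre of the tensor product, since the Heckenberger--Kolb calculi have classical dimension \cite{HKdR}. Hence both sides equal the maximal prolongation.

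Finally, the splitting $V=X\oplus\ol X$ respects the factors, so the bigradings agree. Since $\kappa$ is invariant under each $\zeta_j$, it has no terms mixing different factors.
\end{proof}

\subsection{CQH-K\"ahler Spaces}

It remains to describe the classical factor when $\kappa$ is closed. The argument follows the commutative one \cite{Bor,Mats}, and it completes the proof of Theorem \ref{thm:A}.

\begin{thm}\label{thm:Kahler}
In Theorem \ref{thm:Hermitian}, suppose that $\exd\kappa=0$. Then $(G_0/H_0,\Omega_0^\bullet,\kappa_0)$ is the product of a flag manifold, with its de Rham complex and an invariant K\"ahler structure, and a compact connected abelian group, with an invariant flat K\"ahler foliation whose leaves are dense.
\end{thm}

\begin{proof}
Let $M$ be the closed subgroup generated by $\exp(\fm)$. It is normalised by $H_0$, and connectedness of the calculus gives $MH_0=G_0$. As $M$ contains the identity component of $H_0$, it has finite index, and so $M=G_0$. Write $\fm=\mathfrak{s}\oplus\mathfrak{z}$, with $\mathfrak{s}$ compact semisimple and $\mathfrak{z}$ central. Then $G_0=G_sZ$, where $G_s=\exp(\mathfrak{s})$ and $Z$ is the closure of $\exp(\mathfrak{z})$.

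The form $\kappa_0$ is an $H_0$-invariant $2$-cocycle on $\fm$ with kernel $\fh_0$. By Whitehead's lemmas, it is the sum of an alternating form on $\mathfrak{z}$ and the coboundary of a unique $\lambda\in\mathfrak{s}^\vee$. The stabiliser $L_0\subseteq G_s$ of $\lambda$ is connected, and its Lie algebra lies in $\fh_0$. As $H_0$ fixes $\lambda$, we get $L_0\subseteq H_0\subseteq L_0Z$. Since $G_s\cap Z\subseteq L_0$, it follows that
\[
G_0/H_0\cong G_s/L_0\times Z/(Z\cap H_0).
\]
The foliation and $\kappa_0$ split accordingly. So does the complex structure, because the tangent space of the second factor is the space of $L_0$-fixed vectors.
\end{proof}

The theorem reduces the spectral questions of \cite{DOS}, for arbitrary compact quantum groups, to the same questions for these products.

\begin{cor}
The Dolbeault--Dirac operator of a connected factorisable CQH-K\"ahler space has the same eigenvalues as that of the corresponding product in Theorem \ref{thm:A}. It is Fredholm, or has compact resolvent, if and only if the same is true for the product.
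\end{cor}

\begin{proof}
The equivalence of \S\ref{subsection:deform} transports $\ol\partial$ and the inner product. So it carries each eigenspace to the eigenspace with the same eigenvalue, and it preserves finite-dimensionality. Both operators are diagonalisable \cite[\S4]{DOS}, and the claims follow.
\end{proof}

\subsection{Examples}

\begin{eg}
In complex dimension one we obtain a uniformisation theorem. By Proposition \ref{prop:dim} the object $X$ is invertible, so $\pi(A_X)$ is the group algebra of a cyclic group. Its comodule category has only one unitary fibre functor, up to isomorphism. Hence a connected factorisable CQH-K\"ahler space with $n=1$ is isomorphic to a standard Podle\'s sphere, to the Riemann sphere, or to a compact connected abelian group with a dense flat leaf of complex dimension one. Elliptic curves belong to the last class.
\end{eg}

\begin{eg}
In higher dimension there are non-trivial monoidal deformations. Any unitary $2$-cocycle on the character lattice of a maximal torus of $L$ defines one. This gives the multiparameter quantum flag manifolds, and for the classical factor it gives the toric deformations of flag manifolds.
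\end{eg}

\begin{eg}\label{eg:hyp}
Both hypotheses are needed. Tensoring a CQH-K\"ahler space with any compact quantum group algebra, equipped with the zero calculus, preserves everything except connectedness.

For factorisability, take the de Rham complex of $\mathbb{CP}^2$. Divide it by the primitive $2$-forms and by all forms of degree at least three. The result is a connected CQH-K\"ahler space with $n=1$, for which $X$ has dimension two. So $X$ is not invertible, and the space does not appear in Theorem \ref{thm:A}.
\end{eg}

\appendix

\section{Regular Singular Connections}\label{app:KZ}

In this appendix we state the standard results on flat connections used in \S\ref{section:braid}.

\subsection{Canonical Extensions}

Consider a local system on the complement of a simple normal crossings divisor in a smooth projective variety. Assume that the monodromy around each component $D$ is conjugate to a positive operator. Deligne's \emph{canonical extension} is the unique extension to a vector bundle $\EE$ with a logarithmic connection whose residues $\mathrm{Res}_D$ have purely imaginary eigenvalues \cite[\S II.5]{Del}. The residues are semisimple. The extension is functorial, and it commutes with restriction to curves transverse to the divisor.

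The Atiyah class of $\EE$ is minus the sum of the images of the residues under the Gysin maps \cite[Appendix B]{EV}. On a surface, take the trace of this identity, first as it stands and then after multiplying by the Atiyah class. This gives
\begin{equation}\label{eqn:chern}
c_1(\EE)=-\sum_D\mathrm{Tr}(\mathrm{Res}_D)\,[D],\qquad
2\,\mathrm{ch}_2(\EE)=-\sum_{D,\lambda}\lambda\,\deg(\EE_{D,\lambda}),
\end{equation}
where $\EE_{D,\lambda}\subseteq\EE|_D$ is the $\lambda$-eigenbundle of $\mathrm{Res}_D$.

\subsection{KZ Systems}

A \emph{KZ system} on $m$ points is a finite-dimensional vector space $E$, with operators $P_{ij}=P_{ji}$, such that the equation
\[
\exd f=\sum_{i<j}P_{ij}\,\exd\log(z_i-z_j)\,f
\]
is integrable on $\mathrm{Conf}_m$, and each $P_I:=\sum_{\{i,j\}\subseteq I}P_{ij}$ has purely imaginary spectrum. For disjoint $I$ and $I'$, put $P_{I,I'}:=P_{I\cup I'}-P_I-P_{I'}$. The three terms commute, so $P_{I,I'}$ also has imaginary spectrum.

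For $P$ and $Q$ with imaginary spectrum, the \emph{KZ associator} is $\Phi(P,Q):=f_1^{-1}f_0$. Here $f_0\sim x^P$ and $f_1\sim(1-x)^Q$ are the normalised fundamental solutions on $(0,1)$ of $f'=\big(\frac Px+\frac Q{x-1}\big)f$.

Each ordered bracketing $\tau$ of the labels determines an asymptotic zone in a real chamber. Taking leading coefficients in this zone gives an isomorphism $J_\tau$ from the solutions on the chamber to $E$. The following properties come from the local theory of non-resonant regular singularities \cite{Del,Dri,DCP}, see also \cite[Chapter 4]{NT}.
\begin{enumerate}
\item[(K1)] For $m=3$, every morphism between the solution sheaves of two KZ systems is a constant linear map intertwining the $P_{ij}$, and hence the $J_\tau$.
\item[(K2)] If $\tau'$ comes from $\tau$ by exchanging two blocks $I,I'$ which are bracketed together, and $\beta$ is continuation along the anticlockwise half-turn, then $J_{\tau'}\beta=\exp(\pi\ii P_{I,I'})J_\tau$.
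\item[(K3)] If $\tau'$ comes from $\tau$ by the move $(II')I''\to I(I'I'')$, then $J_{\tau'}=\Phi(P_{I,I'},P_{I',I''})J_\tau$.
\item[(K4)] In the situation of (K3), the operators $P_{I,I'}$, $P_{I,I''}$, $P_{I',I''}$ form a KZ system on three points. With the same maps $J_\tau$, it describes the monodromy along the braids of these three blocks.
\end{enumerate}
Property (K1) is functoriality of the canonical extension. Property (K4) follows from (K2) and (K3).

\section{Quantised Enveloping Algebras}\label{app:DJ}

In this appendix we fix our conventions and recall the standard fibre functor of a Drinfeld category.

Let $(H,t,\theta)$ be as in \S\ref{section:braid}, and let $\fh$ be the complexification of $\fh_\bR$. The Cartan part of $t$ is a real symmetric form $(-,-)$ on weights. On each simple ideal $\fh_i$, it is $\log(q_i)$ times the standard form, for some $q_i>0$. We denote by $U_t(\fh)$ the tensor product of the algebras $U_{q_i}(\fh_i)$ and the enveloping algebra of the centre, with the convention that $U_1(\fh_i)=U(\fh_i)$.

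We include in our quantised enveloping algebras the Cartan subalgebra, and the grouplike elements $K_\mu$, which act on the weight $\nu$ by $e^{(\mu,\nu)}$. For a simple root $\alpha$ of a deformed ideal, with $q_\alpha=e^{(\alpha,\alpha)/2}$, our conventions are
\[
\Delta(E_\alpha)=E_\alpha\otimes1+K_\alpha\otimes E_\alpha,\qquad E_\alpha^*=F_\alpha K_\alpha,\qquad
[E_\alpha,F_\beta]=\delta_{\alpha\beta}\frac{K_\alpha-K_\alpha^{-1}}{q_\alpha-q_\alpha^{-1}}.
\]
The universal $R$-matrix $\mathcal{R}$ acts on a tensor product of vectors of weights $\mu$ and $\nu$ by $e^{(\mu,\nu)}$, plus terms which lower the first weight and raise the second.

For a simple Lie algebra and any $q>0$, the Drinfeld category is unitarily braided equivalent to the category of finite-dimensional unitary type-$1$ modules over the quantised enveloping algebra, and the equivalence preserves highest weights. This is the theorem of Drinfeld and Kazhdan--Lusztig \cite{Dri,KL}, in the unitary form given in \cite[Chapter 4]{NT}. The central part of $t$ does not contribute to the associator.

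Restricting from $H$ to $\fh$, applying this equivalence to each simple ideal, and then forgetting the action, we obtain the \emph{standard fibre functor} of $\DD(H,t,\theta)$. It is unitary and preserves weight multiplicities. Its values are naturally $U_t(\fh)$-modules, and it sends the braiding to $\Sigma_\theta\circ\mathcal{R}$.

\begin{thebibliography}{99}

\bibitem{AS} N. Andruskiewitsch and H.-J. Schneider. A characterization of quantum groups. \emph{J. Reine Angew. Math.}, 577:81--104, 2004.

\bibitem{BG} J. Bhowmick and B. Ghosh. The Levi-Civita connection and Chern connections for cocycle deformations of K\"ahler manifolds. arXiv:2504.03340.

\bibitem{BDV} J. Bichon, A. De Rijdt, and S. Vaes. Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups. \emph{Comm. Math. Phys.}, 262:703--728, 2006.

\bibitem{Boa} P. Boalch. Stokes matrices, Poisson Lie groups and Frobenius manifolds. \emph{Invent. Math.}, 146:479--506, 2001.

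\bibitem{Bor} A. Borel. K\"ahlerian coset spaces of semisimple Lie groups. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 40:1147--1151, 1954.

\bibitem{COR} A. Carotenuto, R. \'O Buachalla, and J. Razzaq. Noncommutative complex structures for the full quantum flag manifold of quantum $SU(3)$. arXiv:2411.07767.

\bibitem{DOS} B. Das, R. \'O Buachalla, and P. Somberg. Compact quantum homogeneous K\"ahler spaces. arXiv:1910.14007.

\bibitem{DOS2} B. Das, R. \'O Buachalla, and P. Somberg. Spectral gaps for twisted Dolbeault--Dirac operators over the irreducible quantum flag manifolds. arXiv:2206.10719.

\bibitem{DCP} C. De Concini and C. Procesi. Hyperplane arrangements and holonomy equations. \emph{Selecta Math.}, 1:495--535, 1995.

\bibitem{DV} A. De Rijdt and N. Vander Vennet. Actions of monoidally equivalent compact quantum groups and applications to probabilistic boundaries. \emph{Ann. Inst. Fourier}, 60:169--216, 2010.

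\bibitem{Del} P. Deligne. \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}. Lecture Notes in Math. 163. Springer, 1970.

\bibitem{DM} P. Deligne and J. S. Milne. Tannakian categories. In \emph{Hodge Cycles, Motives, and Shimura Varieties}, Lecture Notes in Math. 900. Springer, 1982.

\bibitem{DR} S. Doplicher and J. E. Roberts. A new duality theory for compact groups. \emph{Invent. Math.}, 98:157--218, 1989.

\bibitem{Dri} V. G. Drinfeld. On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\ol{\mathbb{Q}}/\mathbb{Q})$. \emph{Leningrad Math. J.}, 2:829--860, 1991.

\bibitem{EV} H. Esnault and E. Viehweg. Logarithmic de Rham complexes and vanishing theorems. \emph{Invent. Math.}, 86:161--194, 1986.

\bibitem{EP} P. Etingof and D. Penneys. Rigidity of non-negligible objects of moderate growth in semisimple braided categories. Preprint, 2024.

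\bibitem{Fau} J. R. Faulkner. On the geometry of inner ideals. \emph{J. Algebra}, 26:1--9, 1973.

\bibitem{HK} I. Heckenberger and S. Kolb. The locally finite part of the dual coalgebra of quantized irreducible flag manifolds. \emph{Proc. London Math. Soc.}, 89:457--484, 2004.

\bibitem{HKdR} I. Heckenberger and S. Kolb. De Rham complex for quantized irreducible flag manifolds. \emph{J. Algebra}, 305:704--741, 2006.

\bibitem{KL} D. Kazhdan and G. Lusztig. Tensor structures arising from affine Lie algebras III. \emph{J. Amer. Math. Soc.}, 7:335--381, 1994.

\bibitem{KW} D. Kazhdan and H. Wenzl. Reconstructing monoidal categories. \emph{Adv. Soviet Math.}, 16:111--136, 1993.

\bibitem{Mat} M. Matassa. K\"ahler structures on quantum irreducible flag manifolds. \emph{J. Geom. Phys.}, 145:103477, 2019.

\bibitem{Mats} Y. Matsushima. Sur les espaces homog\`enes k\"ahl\'eriens d'un groupe de Lie r\'eductif. \emph{Nagoya Math. J.}, 11:53--60, 1957.

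\bibitem{Mug} M. M\"uger. Abstract duality theory for symmetric tensor $*$-categories. Appendix to H. Halvorson, Algebraic quantum field theory, in \emph{Philosophy of Physics}. North-Holland, 2007.

\bibitem{NT} S. Neshveyev and L. Tuset. \emph{Compact Quantum Groups and Their Representation Categories}. Cours Sp\'ecialis\'es 20. Soc. Math. France, 2013.

\bibitem{NY} S. Neshveyev and M. Yamashita. Classification of non-Kac compact quantum groups of $SU(n)$ type. \emph{Int. Math. Res. Not.}, 2016. arXiv:1405.6574.

\bibitem{MMF2} R. \'O Buachalla. Noncommutative complex structures on quantum homogeneous spaces. \emph{J. Geom. Phys.}, 99:154--173, 2016.

\bibitem{MMF3} R. \'O Buachalla. Noncommutative K\"ahler structures on quantum homogeneous spaces. \emph{Adv. Math.}, 322:892--939, 2017.

\bibitem{Pin} C. Pinzari. The braided Doplicher--Roberts program and the Finkelberg--Kazhdan--Lusztig equivalence: a historical perspective, recent progress, and future directions. arXiv:2602.08348.

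\bibitem{Ros} M. Rosso. Quantum groups and quantum shuffles. \emph{Invent. Math.}, 133:399--416, 1998.

\bibitem{Sto} J. V. Stokman. The quantum orbit method for generalized flag manifolds. \emph{Math. Res. Lett.}, 10:469--481, 2003.

\bibitem{TW} I. Tuba and H. Wenzl. On braided tensor categories of type $BCD$. \emph{J. Reine Angew. Math.}, 581:31--69, 2005.

\bibitem{Zhou} X. Zhou. The Riemann--Hilbert problem and inverse scattering. \emph{SIAM J. Math. Anal.}, 20:966--986, 1989.

\end{thebibliography}

\end{document}
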